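\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\rr}{\operatorname{r}}
\newcommand{\brr}{\operatorname{\underline{r}}}

\begin{document}

\title{Border Rank via Bergman Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
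  We bound border rank on a toric variety $X$ of dimension $n$ by the eigenvalues of a Hermitian form. We show that for every point of the ambient
  space the best such bound equals the border rank up to a factor depending only on $X$. For partially symmetric tensors the factor is less than
  $e^n$, and it follows that their border rank is multiplicative up to this factor. For a monomial on any toric variety we obtain the sharp lower
  bound $n!\vol(K)/(n+1)^n$, where $K$ is a convex body in the polytope whose barycenter is the monomial. The case of border rank one is the
  inequality in Ehrhart's volume conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

The border rank of a point $F$ with respect to a variety $X \subseteq \PP^N$ is the least $r$ such that $F$ lies on the $r$-th secant variety of $X$.
We denote it by $\brr(F)$. See \cite{landsberg} for the general theory. In \cite{galazka}, Ga\l{}\k{a}zka extends apolarity and the catalecticant bound
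to toric varieties, and finds the border ranks of several monomials on toric surfaces. His examples show that already there border rank can be either
smaller or larger than cactus rank.

Most lower bounds for border rank are ranks of matrices depending linearly on $F$, see \cite{landsberg_ottaviani}. For the limits of this approach see
\cite{buczynski}, and for a non-linear variant see \cite{dolezalek_michalek}. Border apolarity \cite{buczynska_buczynski} characterizes border rank on
smooth toric varieties in terms of limits of ideals of points. To get a lower bound from it, one has to exclude all the candidate ideals.

In this paper we give a lower bound of a different kind. It is certified by one Hermitian inner product, and it comes from the positivity of Bergman
spaces. Its main feature is that it has a converse: if no inner product gives a good bound, then $F$ does have a short border decomposition. For
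monomials the inner product can be found by convex optimization, and the bound becomes a volume.

\subsection{Main results}\label{subsection:main_results}

Let $X$ be a complex projective toric variety of dimension $n \geq 1$, and let $u_1,\dots,u_l \in \ZZ^n$ be the primitive generators of the rays of its
fan. As in \cite{galazka}, we write $S = \CC[x_1,\dots,x_l]$ for the Cox ring and $T = \CC[y_1,\dots,y_l]$ for its graded dual. Fix a very ample class
$\alpha$ and a monomial $x^a$ of degree $\alpha$. Set
\begin{equation}\label{equation:polytope}
  P = \{ m \in \RR^n \mid \langle m, u_i \rangle \geq -a_i - 1 \text{ for } i = 1,\dots,l \}\text{.}
\end{equation}
This is the polytope of $\alpha - K_X$. We call a positive integer $k$ \emph{admissible} if $kP$ has integral vertices. By Cramer's rule, there is a
$k$ depending only on $X$ which is admissible for all $\alpha$. If $\alpha - K_X$ is Cartier and nef, for instance if $X$ is smooth and Fano, then
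every $k$ is admissible.

Let $k$ be admissible. Let $A$ be the set of lattice points of $kP$, and let $B$ be the set of interior lattice points of $P$. We denote by $L_A$ and
$L_B$ the spaces of Laurent polynomials on $\TT = (\CC^*)^n$ with exponents in $A$ and $B$. Division by $x^a$ identifies $S_\alpha$ with $L_B$, and
hence $T_\alpha$ with $L_B^*$.

Take a Hermitian inner product $h$ on $L_A$ with an orthonormal basis $s_1,\dots,s_N$. It gives a function on $\TT$ and a norm on $L_B$:
\begin{equation}\label{equation:norm}
  \Psi_h = |s_1|^2 + \dots + |s_N|^2\text{,} \qquad \|f\|_h^2 = \int_{\TT} |f|^2\, \Psi_h^{-1/k}\, d\nu\text{,}
\end{equation}
where $\nu$ is a Haar measure. For a non-zero $F \in L_B^*$, let $f_F \in L_B$ be a unit vector orthogonal to $\ker F$. Consider the Hermitian form on
$L_A$ given by
\begin{equation}\label{equation:form}
  Q_{F,h}(s) = \int_{\TT} |s f_F|^2\, \Psi_h^{-1-1/k}\, d\nu\text{.}
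\end{equation}
Its trace with respect to $h$ is $1$. Let $\|Q_{F,h}\|$ be its largest eigenvalue with respect to $h$. We define the \emph{Bergman rank} of $F$ as
\begin{equation}\label{equation:bergman_rank}
  \beta_k(F) = \sup_h \frac{1}{\|Q_{F,h}\|}\text{.}
\end{equation}
It is a real number between $1$ and $N$. Our first main result is:

\begin{theorem}\label{theorem:duality}
  Let $0 \neq F \in T_\alpha$, and let $k$ be admissible.
  \begin{enumerate}[(1)]
    \item We have
      \begin{equation*}
        \binom{n + (n+1)k}{n}^{-1} \beta_k(F) \leq \brr(F) \leq \beta_k(F)\text{.}
      \end{equation*}
    \item If $X$ is a product of projective spaces, then $\brr(F) \leq k^{-n}\beta_k(F)$.
  \end{enumerate}
\end{theorem}

So the Bergman rank determines the border rank up to a factor which depends neither on $F$ nor on the embedding. On a smooth toric Fano variety we may
take $k = 1$, and the factor is $\binom{2n+1}{n} < 4^n$. For partially symmetric tensors we may let $k \to \infty$, and the factor tends to
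\begin{equation*}
  \frac{(n+1)^n}{n!} < e^n\text{.}
\end{equation*}
The theorem is of interest when the degrees are large compared with $n$. It says nothing useful about large tensors of order three. We discuss the
sharpness of both bounds in Remark \ref{remark:sharpness}. The lower bound is proven in Section \ref{section:lower_bound}, and the upper bounds in
Section \ref{section:upper_bound}.

Border rank is submultiplicative under the tensor product, and the inequality can be strict, see \cite{christandl_gesmundo_jensen}. Bergman rank is
supermultiplicative. This limits the possible drop.

\begin{corollary}\label{corollary:products}
  Let $X_1,\dots,X_p$ be Segre-Veronese varieties whose dimensions sum to $n$, and let $F_i$ be a non-zero tensor in the linear span of $X_i$. Then on
  $X_1 \times \dots \times X_p$ we have
  \begin{equation*}
    \brr(F_1 \otimes \dots \otimes F_p) \geq \frac{n!}{(n+1)^n}\, \brr(F_1) \cdots \brr(F_p)\text{.}
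  \end{equation*}
  In particular, $\lim_{p \to \infty} \brr(F_1^{\otimes p})^{1/p} \geq e^{-\dim X_1}\brr(F_1)$.
\end{corollary}

See Subsection \ref{subsection:products} for the proof. Our second main result concerns monomials on arbitrary, possibly singular, toric varieties. We
normalize the volume so that $\ZZ^n$ has covolume $1$.

\begin{theorem}\label{theorem:monomials}
  Let $y^a \in T_\alpha$ be a monomial, and let $P$ be the polytope \eqref{equation:polytope}.
  \begin{enumerate}[(1)]
    \item For every convex body $K \subseteq P$ with barycenter $0$ we have
      \begin{equation*}
        \brr(y^a) \geq \frac{n!}{(n+1)^n} \vol(K)\text{.}
      \end{equation*}
    \item Suppose all $a_i$ are positive. Then there is a convex body $K \subseteq P$ with barycenter $0$ such that for all $j \geq 1$ the monomial
      $y^{ja} \in T_{j\alpha}$ satisfies
      \begin{equation*}
        \frac{n!}{(n+1)^n} \vol(jK) \leq \brr(y^{ja}) \leq \#(jK \cap \ZZ^n)\text{.}
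      \end{equation*}
  \end{enumerate}
\end{theorem}

The constant in point (1) is the best possible in every dimension. In comparison, the catalecticant bound of \cite[Section 5]{galazka} gives
$2^{-n}\vol(K \cap -K)$. This is at least $4^{-n}\vol(K)$ by \cite{milman_pajor}. The later improvements, surveyed in \cite[Section 1]{liu}, remain
exponentially far from $n!/(n+1)^n$.

We prove Theorem \ref{theorem:monomials} in Section \ref{section:monomials}, in a form which applies to every convex body $K$ with barycenter $0$
(Proposition \ref{proposition:volume}). If $0$ is the only interior lattice point of $K$, then the border rank in question is $1$, and we get $\vol(K)
\leq (n+1)^n/n!$. This was conjectured by Ehrhart \cite{ehrhart} and proven recently in \cite[Chapter 8]{openai}. For the equality case, see
\cite{liu}.

The proof in \cite{openai} is the closest earlier work, and our lower bound owes its outline to it. That proof combines the count of vanishing orders
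from \cite{fujita} with the convexity argument from \cite{berman_berndtsson}, at one point and in a Bergman space of dimension one. We use $r$ points
and the dual norm of a functional. The study of the growth of such dual norms comes from \cite{berndtsson_lempert}. We also replace the
Monge-Amp\`ere equation by inner products on one finite-dimensional space, as is done for Fano manifolds in \cite{rubinstein_tian_zhang}. This is what
allows the points to collide or to leave the torus. The converse has no counterpart in \cite{openai}. Its last step uses the idea of volume sampling
\cite{volume_sampling}.

Finally, in Section \ref{section:examples} we use Theorem \ref{theorem:monomials} to find exact border ranks. The examples include families of monomials
on weighted projective spaces of every dimension, and on the fake weighted projective plane considered in \cite{galazka}.

\section{Border rank and Laurent polynomials}

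In this section we restate the problem on the torus. For a finite set $B \subseteq \ZZ^n$, let $L_B$ be the span of the monomials $z^b$ with $b \in B$.
A point $p \in \TT$ gives the evaluation $\ev_p \in L_B^*$. For $b \in B$, let $\delta_b \in L_B^*$ be the functional which takes the coefficient of
$z^b$.

\begin{definition}\label{definition:border_rank}
  The \emph{border rank} of a non-zero $F \in L_B^*$ is the least $r$ such that $F$ is a limit of functionals $c_1 \ev_{p_1} + \dots + c_r \ev_{p_r}$
  with $c_i \in \CC$ and $p_i \in \TT$.
\end{definition}

In the setting of Subsection \ref{subsection:main_results}, the embedding $X \hookrightarrow \PP T_\alpha$ sends $p \in \TT$ to $[\ev_p]$, see
\cite[Chapters 5 and 6]{cox_little_schenck}. The torus is dense in $X$, and a constructible set has the same closure in the Zariski and Euclidean
topologies. Hence Definition \ref{definition:border_rank} agrees with the usual one. The monomial $y^a$ corresponds to the constant term $\delta_0$.

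If $B' \subseteq B$, then restriction to $L_{B'}$ does not increase border rank. We will need two elementary upper bounds.

\begin{proposition}\label{proposition:lattices}
  Suppose $0 \in B$. Take $\xi \in \RR^n$, and let $B_\xi = \{ b \in B \mid \langle b, \xi \rangle \leq 0 \}$.
  \begin{enumerate}[(1)]
    \item We have $\brr(\delta_0) \leq \# B_\xi$.
    \item If $\Lambda \subseteq \ZZ^n$ is a subgroup of finite index and $\Lambda \cap B_\xi = \{0\}$, then $\brr(\delta_0) \leq [\ZZ^n : \Lambda]$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  In both cases there is a combination of the required number of evaluations which agrees with $\delta_0$ on $L_{B_\xi}$. In (1) this is because
  evaluations span $L_{B_\xi}^*$. In (2) we take the average over the finite group $\operatorname{Hom}(\ZZ^n/\Lambda, \CC^*) \subseteq \TT$. Now
  multiply all the points by $(\varepsilon^{\xi_1},\dots,\varepsilon^{\xi_n})$, where $\varepsilon > 0$. The value of the combination on $z^b$ gets
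  multiplied by $\varepsilon^{\langle b,\xi\rangle}$. So the combination tends to $\delta_0$ on all of $L_B$ as $\varepsilon \to 0$.
\end{proof}

\section{Bergman spaces}\label{section:bergman}

In Sections \ref{section:bergman}--\ref{section:upper_bound} we work in a more general setting. Let $A \subseteq \ZZ^n$ be any finite set, let $N = \#A$,
and let $k$ be a positive integer. Let $B$ be the set of lattice points in the interior of $\frac{1}{k}\conv A \subseteq \RR^n$. We assume that $B$ is
not empty. We define $\Psi_h$, $\|\cdot\|_h$, $Q_{F,h}$ and $\beta_k(F)$ by Equations \eqref{equation:norm}--\eqref{equation:bergman_rank}. The dual norm
on $L_B^*$ is also denoted by $\|\cdot\|_h$.

\subsection{Weighted norms}

Any two of the functions $\Psi_h$ are bounded by constant multiples of each other, locally uniformly in the inner products. So the convergence of our
integrals does not depend on $h$, the norms depend smoothly on $h$, and we may differentiate under the integral sign. The following fact is standard,
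compare \cite[Section 2]{liu}.

\begin{lemma}\label{lemma:bergman_space}
  A holomorphic function $f$ on $\TT$ satisfies $\int |f|^2 \Psi_h^{-1/k} d\nu < \infty$ if and only if $f \in L_B$.
\end{lemma}
\begin{proof}
  We may replace $\Psi_h$ by $\max_{m \in A}|z^m|^2$. This weight is invariant under the compact torus. By Parseval's identity for the Laurent
  expansion, it is enough to consider $f = z^b$. In the coordinates $\xi_i = \log|z_i|^2$, the integral is a constant multiple of
  \begin{equation*}
    \int_{\RR^n} \exp\Big(-\frac{1}{k}\max_{m \in A}\langle m - kb, \xi\rangle\Big)\, d\xi\text{.}
  \end{equation*}
  If $b \in B$, then the maximum is at least $c|\xi|$ for some $c > 0$, and the integral converges. Otherwise the maximum is non-positive on a
  half-line. Since it is a Lipschitz function, it is bounded above on a tube around this half-line, and the integral diverges.
\end{proof}

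Take an $h$-orthonormal basis $s_1,\dots,s_N$ of $L_A$ and real numbers $\lambda_1,\dots,\lambda_N$. For $t \in \RR$, let $h_t$ be the inner product in
which the vectors $e^{\lambda_j t/2}s_j$ are orthonormal. Thus
\begin{equation*}
  \Psi_{h_t} = \sum_{j} e^{\lambda_j t}|s_j|^2\text{.}
\end{equation*}
We call $(h_t)$ the \emph{geodesic} from $h$ with basis $(s_j)$ and weights $(\lambda_j)$. We write $\|\cdot\|_t$ for $\|\cdot\|_{h_t}$, and $G_t$ for
the Gram matrix of $\|\cdot\|_t$ in a fixed basis of $L_B$.

We need one more Hermitian form on $L_A$. If $(f_i)$ is a basis of $L_B$ orthonormal for $\|\cdot\|_h$, we set
\begin{equation*}
  Q_{B,h}(s) = \sum_i \int_{\TT} |s f_i|^2\, \Psi_h^{-1-1/k}\, d\nu\text{.}
\end{equation*}
This does not depend on the choice of $(f_i)$.

\begin{lemma}\label{lemma:derivatives}
  Along a geodesic we have, for every non-zero $F \in L_B^*$,
  \begin{align*}
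    \frac{d}{dt}\Big|_{t=0} \log\|F\|_t^2 &= \frac{1}{k}\sum_j \lambda_j Q_{F,h}(s_j)\text{,} \\
    \frac{d}{dt}\Big|_{t=0} \log\det G_t &= -\frac{1}{k}\sum_j \lambda_j Q_{B,h}(s_j)\text{.}
  \end{align*}
\end{lemma}
\begin{proof}
  Compute $G_t$ in a basis $(f_i)$ which is orthonormal for $t = 0$ and has $f_1 = f_F$. Then $G_0 = I$, and
  \begin{equation*}
    (G'_0)_{ii} = -\frac{1}{k}\sum_j \lambda_j \int_{\TT}|s_j f_i|^2\, \Psi_h^{-1-1/k}\, d\nu\text{.}
  \end{equation*}
  As $F(f_i) = 0$ for $i > 1$, we have $\|F\|_t^2 = |F(f_1)|^2 (G_t^{-1})_{11}$. So the first derivative in the statement is $-(G'_0)_{11}$, and the
  second one is the trace of $G'_0$.
\end{proof}

\subsection{Convexity}

The only deep result that we use is the following theorem of Berndtsson. It is \cite[Theorem 1.1]{berndtsson} stated for the dual bundle, see also
\cite[Section 3]{berndtsson_lempert}.

\begin{theorem}\label{theorem:berndtsson}
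  Let $\Omega \subseteq \CC^n$ be a bounded strictly pseudoconvex domain with smooth boundary. Let $\phi$ be smooth and plurisubharmonic on a
  neighbourhood of $\CC \times \overline{\Omega}$. For $\zeta \in \CC$, give the space of square-integrable holomorphic functions on $\Omega$ the $L^2$
  norm with weight $e^{-\phi(\zeta,\cdot)}$. If $\zeta \mapsto \eta_\zeta$ is a holomorphic family of continuous functionals on this space, then the
  logarithm of the dual norm of $\eta_\zeta$ is a subharmonic function of $\zeta$.
\end{theorem}

\begin{proposition}\label{proposition:convexity}
  Along every geodesic:
  \begin{enumerate}[(1)]
    \item the function $t \mapsto \log\|F\|_t^2$ is convex for each non-zero $F \in L_B^*$,
    \item the function $t \mapsto \log\det G_t$ is concave.
  \end{enumerate}
\end{proposition}
\begin{proof}
  The function
  \begin{equation*}
    \phi(\zeta, z) = \frac{1}{k}\log\sum_j |e^{\lambda_j\zeta/2}s_j(z)|^2 + \log|z_1 \cdots z_n|^2
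  \end{equation*}
  is smooth and plurisubharmonic on $\CC \times \TT$. Put $t = \operatorname{Re}\zeta$. We may normalize $\nu$ so that $e^{-\phi}$ times the Lebesgue
  measure is $\Psi_{h_t}^{-1/k}\nu$. For $R > 2n$, the domains
  \begin{equation*}
    \Omega_R = \Big\{ z \in \TT \Bigm| \sum_i (|z_i|^2 + |z_i|^{-2}) < R \Big\}
  \end{equation*}
  satisfy the assumptions of Theorem \ref{theorem:berndtsson}. They contain the compact torus and exhaust $\TT$.

  A Laurent coefficient is an integral over the compact torus. So each $\eta = \sum c_b \delta_b \in L_B^*$ is a continuous functional on the Bergman
  space of $\Omega_R$. Let $\|\eta\|_{t,R}$ be its norm there. This norm is non-increasing in $R$, and it is at least $\|\eta\|_t$. We claim that it
  tends to $\|\eta\|_t$. Take unit vectors $f_R$ on which the norms are attained. By Montel's theorem, a subsequence converges locally uniformly to a
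  holomorphic function $f$ on $\TT$. By Fatou's lemma $\|f\|_t \leq 1$, so $f \in L_B$ by Lemma \ref{lemma:bergman_space}. Since $\eta(f_R) \to \eta(f)$,
  the claim follows.

  A decreasing limit of subharmonic functions is subharmonic. Hence $\log\|\eta_\zeta\|^2_{\operatorname{Re}\zeta}$ is subharmonic for every holomorphic
  family $\eta_\zeta \in L_B^*$. A constant family gives (1).

  For (2), fix $t_0$. Let $D(t)$ be the Gram matrix of the dual norm in a basis of $L_B^*$ which is orthonormal at $t_0$. Then $\det D(t) \cdot \det G_t$
  is constant. Put
  \begin{equation*}
    E(\zeta) = I - \tfrac{1}{2}(\zeta - t_0)D'(t_0)\text{,} \qquad \tilde{D}(\zeta) = E(\zeta)^*\, D(\operatorname{Re}\zeta)\, E(\zeta)\text{.}
  \end{equation*}
  Then $\tilde{D}(\zeta) = I + O(|\zeta - t_0|^2)$. The diagonal entries of $\tilde{D}$ are the squared norms of holomorphic families, namely of the
  columns of $E$. So at $\zeta = t_0$ the Laplacians satisfy
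  \begin{equation*}
    \Delta\log\det\tilde{D} = \sum_i \Delta\tilde{D}_{ii} = \sum_i \Delta\log\tilde{D}_{ii} \geq 0\text{.}
  \end{equation*}
  As $\log|\det E|^2$ is harmonic near $t_0$, we get $(\log\det D)''(t_0) \geq 0$.
\end{proof}

\subsection{Balanced inner products}

For the functionals $\delta_b$ we can prescribe the eigenvalues of the form \eqref{equation:form}. The only constraint is the position of the
barycenter.

\begin{proposition}\label{proposition:balanced}
  Let $B_0 \subseteq B$ be non-empty. For each $b \in B_0$, let $\pi^b = (\pi^b_m)_{m \in A}$ be a probability distribution on $A$ with mean $kb$. Then
  for every $\varepsilon > 0$ there is an inner product $h$ such that the monomials in $L_B$ are orthogonal for $\|\cdot\|_h$, and
  \begin{equation*}
    \Big\|\sum_{b \in B_0} Q_{\delta_b,h}\Big\| \leq \max_{m \in A}\sum_{b \in B_0}\pi^b_m + \varepsilon\text{.}
  \end{equation*}
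\end{proposition}
\begin{proof}
  The point $kb$ is in the interior of $\conv A$, so it is the mean of some strictly positive distribution on $A$. Mixing in a small amount of it, we
  may assume that all $\pi^b_m$ are positive. We will then prove the statement with $\varepsilon = 0$. For $w \in \RR^A$ let
  \begin{equation*}
    \Gamma_b(w) = k\log\int_{\RR^n}\Big(\sum_{m \in A}e^{w_m + \langle m - kb,\xi\rangle}\Big)^{-1/k}d\xi + \sum_{m \in A}\pi^b_m w_m\text{.}
  \end{equation*}
  This function does not change when we add a constant to all $w_m$. It also does not change when we add $\langle m - kb, \xi_0\rangle$ to $w_m$: the
  integral is invariant under translations, and $\pi^b$ has mean $kb$. So $\Gamma_b$ is a function on the quotient $W$ of $\RR^A$ by the space of affine
  functions of $m$.

  We show that $\Gamma_b$ tends to $-\infty$ at infinity in $W$. The function $g(\xi) = \max_m(w_m + \langle m - kb,\xi\rangle)$ attains its minimum.
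  Changing $w$ within its class, we may assume that $\min g = g(0) = 0$. Then all $w_m \leq 0$, and $g(\xi) \geq \max(0, c|\xi| - \|w\|_\infty)$ for a
  constant $c > 0$ independent of $w$. The integrand is at most $e^{-g/k}$, so the integral is $O((1 + \|w\|_\infty)^n)$. Therefore
  \begin{equation*}
    \Gamma_b(w) \leq C + kn\log(1 + \|w\|_\infty) - \|w\|_\infty\min_m\pi^b_m\text{,}
  \end{equation*}
  as desired. It follows that $\sum_{b \in B_0}\Gamma_b$ attains its maximum at some $w$.

  Let $h$ be the inner product with orthonormal basis $s_m = e^{w_m/2}z^m$. The function $\Psi_h$ is invariant under the compact torus. Hence the
  monomials in $L_B$ are orthogonal, $f_{\delta_b} = z^b/\|z^b\|_h$, and each $Q_{\delta_b,h}$ is diagonal in the basis $(s_m)$. Differentiation gives
  \begin{equation*}
    \frac{\partial\Gamma_b}{\partial w_m} = \pi^b_m - Q_{\delta_b,h}(s_m)\text{.}
  \end{equation*}
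  So the eigenvalues of $\sum_b Q_{\delta_b,h}$ are the numbers $\sum_b\pi^b_m$.
\end{proof}

\section{Lower bound on border rank}\label{section:lower_bound}

\begin{proposition}\label{proposition:lower_bound}
  For every non-zero $F \in L_B^*$ and every inner product $h$ on $L_A$ we have
  \begin{equation*}
    \brr(F)\binom{n + (n+1)k}{n}\|Q_{F,h}\| \geq 1\text{.}
  \end{equation*}
\end{proposition}
\begin{proof}
  Let $r = \brr(F)$ and $D = (n+1)k$.

  \emph{Claim:} there is a geodesic from $h$, with basis $(s_j)$ and weights $\lambda_j \in \{0,1,\dots,D\}$, such that
  \begin{align}
    \#\{j \mid \lambda_j \leq d\} &\leq r\binom{n+d}{n} && \text{for } 0 \leq d < D\text{,} \label{equation:count} \\
    \|F\|_t^2 &\leq e^{nt}\|F\|_0^2 && \text{for } t \geq 0\text{.} \label{equation:growth}
  \end{align}

  First suppose that $F = c_1\ev_{p_1} + \dots + c_r\ev_{p_r}$. Let $V_d \subseteq L_A$ be the space of polynomials vanishing to order at least $d$ at
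  all the points $p_i$. Choose an $h$-orthonormal basis $(s_j)$ such that each of the spaces $L_A = V_0 \supseteq V_1 \supseteq \dots \supseteq V_D$ is
  spanned by a part of it. Let $\lambda_j$ be the largest $d \leq D$ with $s_j \in V_d$. The left-hand side of \eqref{equation:count} is the codimension
  of $V_{d+1}$. Each point imposes at most $\binom{n+d}{n}$ conditions, so \eqref{equation:count} holds.

  Fix a small $\rho > 0$. For $t \geq 0$ consider the ball of radius $\rho e^{-t/2}$ around $p_i$. On this ball $|s_j|^2 = O(e^{-\lambda_j t})$, so
  $\Psi_{h_t}$ is bounded above by a constant independent of $t$. The volume of the ball is a constant times $e^{-nt}$. The sub-mean value inequality for
  $|f|^2$ now gives
  \begin{equation*}
    |f(p_i)|^2 \leq Ce^{nt}\|f\|_t^2 \quad \text{for all } f \in L_B\text{.}
  \end{equation*}
  Hence $\log\|F\|_t^2 - nt$ is bounded above on $[0,\infty)$. By Proposition \ref{proposition:convexity} it is convex, so it is non-increasing. This
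  is \eqref{equation:growth}. Notice that the constants, which depended on the points and on the coefficients $c_i$, have disappeared.

  In general, $F$ is the limit of a sequence of non-zero functionals of the above form, and each of them has its own geodesic. There are finitely many
  possible weights, and the $h$-orthonormal bases form a compact set. So, after passing to a subsequence, the weights are constant and the bases
  converge. For fixed $t$, both sides of \eqref{equation:growth} are continuous in the functional and in the basis. The limit geodesic proves the claim.

  Let $q_j = Q_{F,h}(s_j)$. These numbers sum to $1$, and each is at most $\|Q_{F,h}\|$. We differentiate \eqref{equation:growth} at $t = 0$ and use Lemma
  \ref{lemma:derivatives}. Together with \eqref{equation:count}, this gives
  \begin{align*}
    nk \geq \sum_j\lambda_j q_j &= \sum_{d=0}^{D-1}\Big(1 - \sum_{j \mid \lambda_j \leq d}q_j\Big)
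    \geq D - r\|Q_{F,h}\|\sum_{d=0}^{D-1}\binom{n+d}{n} \\
    &= D - r\|Q_{F,h}\|\binom{n+D}{n+1} = (n+1)k - kr\|Q_{F,h}\|\binom{n+D}{n}\text{.}
  \end{align*}
  Dividing by $k$, we get the statement.
\end{proof}

\section{Upper bound on border rank}\label{section:upper_bound}

Here we prove the converse. If all the forms $Q_{F,h}$ have a large eigenvalue, then we can make the norm of $F$ very small while keeping control of the
Gram determinant. First we show how this produces points.

\subsection{From measures to points}

Fix a basis $f_1,\dots,f_p$ of $L_B$. We identify $F \in L_B^*$ with the column $(F(f_i))_i \in \CC^p$, and we write $v(z)$ for the column of $\ev_z$. A
positive measure $\mu$ on $\TT$ for which all $f_i$ are square-integrable has the Gram matrix $G = \int vv^*d\mu$. If $G$ is invertible, then the
squared dual norm of $F$ is $F^*G^{-1}F$.

\begin{lemma}\label{lemma:sampling}
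  Let $F \in L_B^*$ be non-zero, and let $R$ and $C$ be constants. Suppose that for every $\tau > 0$ there is a measure $\mu_\tau$ whose Gram matrix
  $G(\tau)$ satisfies
  \begin{equation*}
    G(\tau) \geq I\text{,} \qquad \det G(\tau) \leq e^{R\tau}\text{,} \qquad F^*G(\tau)^{-1}F \leq Ce^{-\tau}\text{.}
  \end{equation*}
  Then $\brr(F) \leq R$.
\end{lemma}
\begin{proof}
  Let $\gamma_1 \geq \dots \geq \gamma_p \geq 1$ be the eigenvalues of $G(\tau)$, and let $w_1,\dots,w_p$ be corresponding orthonormal eigenvectors. Along
  a sequence $\tau \to \infty$, each $w_i$ converges to a vector $\bar{w}_i$, and each $\tau^{-1}\log\gamma_i$ converges to a number $\ell_i \geq 0$. We
  have $\sum\ell_i \leq R$. So the number $d$ of indices with $\ell_i \geq 1$ is at most $R$. For $i > d$ we get
  \begin{equation*}
    |w_i^*F|^2 \leq \gamma_i\, F^*G(\tau)^{-1}F \leq C\gamma_i e^{-\tau} \to 0\text{.}
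  \end{equation*}
  Hence $F$ lies in the span $W$ of $\bar{w}_1,\dots,\bar{w}_d$. In particular $d \geq 1$. It is enough to show that $W$ is a limit of spans of $d$
  evaluations. This is clear if $d = p$, so assume $d < p$. Then
  \begin{equation*}
    \varepsilon = \binom{p}{d}\frac{\gamma_{d+1}}{\gamma_d} \to 0\text{.}
  \end{equation*}

  For a $d$-element set $J \subseteq \{1,\dots,p\}$, consider the function on $\TT^d$ given by
  \begin{equation*}
    D_J(z^{(1)},\dots,z^{(d)}) = \det\big(w_j^*v(z^{(i)})\big)_{j \in J,\ 1 \leq i \leq d}\text{.}
  \end{equation*}
  The functions $w_j^*v$ are orthogonal in $L^2(\mu_\tau)$, with squared norms $\gamma_j$. Expanding the determinant, we get
  \begin{equation*}
    \int_{\TT^d}|D_J|^2\, d\mu_\tau^{\otimes d} = d!\prod_{j \in J}\gamma_j\text{.}
  \end{equation*}
  Let $J_0 = \{1,\dots,d\}$. For $J \neq J_0$ this integral is at most $\gamma_{d+1}/\gamma_d$ times the integral for $J_0$. So the function
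  $\varepsilon|D_{J_0}|^2 - \sum_{J \neq J_0}|D_J|^2$ has a positive integral, and it is positive at some $(z^{(1)},\dots,z^{(d)})$. The values $D_J$ at this
  tuple are the Pl\"ucker coordinates of the span of $v(z^{(1)}),\dots,v(z^{(d)})$ in the basis $(w_j)$. As $\varepsilon \to 0$, these spans converge to $W$.
\end{proof}

\subsection{The descent}

\begin{proposition}\label{proposition:upper_bound}
  For every non-zero $F \in L_B^*$ and every inner product $h_0$ on $L_A$ we have
  \begin{equation*}
    \brr(F) \leq \|Q_{B,h_0}\|\,\beta_k(F)\text{.}
  \end{equation*}
\end{proposition}
\begin{proof}
  Let $\theta = \|Q_{B,h_0}\|$, and take any $c > \beta_k(F)$. Then $\|Q_{F,h}\| > 1/c$ for all $h$. We will show that $\brr(F) \leq c\theta$.

  Let $s$ be a column whose entries form an $h_0$-orthonormal basis of $L_A$. We identify a positive definite Hermitian $N \times N$ matrix $H$ with the
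  inner product in which the entries of $H^{1/2}s$ are orthonormal. Then $\Psi_H = s^*Hs$, and $h_0$ corresponds to $I$. Fix $\tau > 0$. The set
  \begin{equation*}
    \mathcal{C} = \{H \mid 0 < H \leq I,\ \det H \geq e^{-kc\tau}\}
  \end{equation*}
  is compact. Let $H \in \mathcal{C}$ be a point at which the function
  \begin{equation*}
    \Phi(H) = k\log\|F\|_H^2 - \frac{1}{c}\log\det H
  \end{equation*}
  attains its minimum.

  \emph{Claim:} $\det H = e^{-kc\tau}$. Suppose not. Choose an $H$-orthonormal basis whose first vector is an eigenvector for the largest eigenvalue of
  $Q_{F,H}$. Let $(H_t)$ be the geodesic with this basis and weights $(-1,0,\dots,0)$. For $t \geq 0$ we have $H_t \leq H$ and $\det H_t = e^{-t}\det H$.
  So $H_t \in \mathcal{C}$ for small $t > 0$. By Lemma \ref{lemma:derivatives}, the derivative of $\Phi(H_t)$ at $0$ is $-\|Q_{F,H}\| + 1/c < 0$. This
  contradicts the minimality.

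  The inequality $\Phi(H) \leq \Phi(I)$ now reads
  \begin{equation*}
    \|F\|_H^2 \leq e^{-\tau}\|F\|_{h_0}^2\text{.}
  \end{equation*}
  Let $\mu_\tau = \Psi_H^{-1/k}\nu$, and let $G(\tau)$ be its Gram matrix in a basis of $L_B$ orthonormal for $\|\cdot\|_{h_0}$. Since $H \leq I$, we have
  $\Psi_H \leq \Psi_{h_0}$, and so $G(\tau) \geq I$.

  It remains to bound the determinant. Diagonalizing $H$, we find a geodesic from $h_0$ which reaches $H$ at $t = 1$. Let $(s_j)$ be its basis. Its
  weights are the logarithms of the eigenvalues of $H$, so $\lambda_j \leq 0$ and $\sum\lambda_j = -kc\tau$. A concave function lies below its tangent line.
  Hence Proposition \ref{proposition:convexity} and Lemma \ref{lemma:derivatives} give
  \begin{equation*}
    \log\det G(\tau) \leq \frac{1}{k}\sum_j(-\lambda_j)Q_{B,h_0}(s_j) \leq c\theta\tau\text{.}
  \end{equation*}
  We conclude by Lemma \ref{lemma:sampling} with $R = c\theta$.
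\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:duality}]
  As $k$ is admissible, $\conv A = kP$. So the set $B$ of Subsection \ref{subsection:main_results} is the same as in Section \ref{section:bergman}. The
  lower bound is Proposition \ref{proposition:lower_bound}.

  For the upper bounds we use Proposition \ref{proposition:upper_bound}, with $h_0$ given by Proposition \ref{proposition:balanced} for $B_0 = B$. The
  monomials in $L_B$ are then orthogonal, so $Q_{B,h_0} = \sum_{b \in B}Q_{\delta_b,h_0}$. Letting $\varepsilon \to 0$, we get
  \begin{equation}\label{equation:spreading}
    \brr(F) \leq \beta_k(F)\max_{m \in A}\sum_{b \in B}\pi^b_m
  \end{equation}
  for any distributions $\pi^b$ on $A$ with means $kb$. Taking for $\pi^b$ the point mass at $kb$, we obtain (1).

  For (2), first let $X = \PP^n$. The ray generators are $e_1,\dots,e_n$ and $-e_1 - \dots - e_n$. Take independent random variables $t_0,\dots,t_n$,
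  uniform on $\{0,\dots,k-1\}$, and set
  \begin{equation*}
    \sigma = (t_1 - t_0,\ t_2 - t_1,\ \dots,\ t_n - t_{n-1})\text{.}
  \end{equation*}
  This vector has mean $0$, it is uniformly distributed modulo $k\ZZ^n$, and $\langle\sigma,u\rangle \geq -k$ for each ray generator $u$. For a product
  of projective spaces we take an independent such vector for each factor, and the same three properties hold. So for $b \in B$ the vector $kb + \sigma$
  lies in $A$. Let $\pi^b$ be its distribution. Then $\sum_b\pi^b_m$ is at most the probability that $\sigma \equiv m$ modulo $k\ZZ^n$, which is $k^{-n}$.
  Now (2) follows from \eqref{equation:spreading}.
\end{proof}

\subsection{Tensor products}\label{subsection:products}

\begin{proof}[Proof of Corollary \ref{corollary:products}]
  Let $F = F_1 \otimes \dots \otimes F_p$. The sets $A$ and $B$ for the product are the products of the sets for the factors. Given inner products $h_i$
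  for the factors, let $h$ be their tensor product. Then $\Psi_h$ is the product of the $\Psi_{h_i}$, and $f_F$ is the product of the $f_{F_i}$. Hence
  $Q_{F,h}$ is the tensor product of the forms $Q_{F_i,h_i}$, and $\beta_k(F) \geq \prod\beta_k(F_i)$. By Theorem \ref{theorem:duality},
  \begin{equation*}
    \binom{n + (n+1)k}{n}\brr(F) \geq \beta_k(F) \geq \prod_i\beta_k(F_i) \geq k^n\prod_i\brr(F_i)\text{.}
  \end{equation*}
  We let $k \to \infty$ to get the first statement. The second one follows, because $(n+1)^n/n! = \prod_{j=1}^n(1 + 1/j)^j < e^n$.
\end{proof}

\section{Monomials}\label{section:monomials}

\begin{proposition}\label{proposition:volume}
  Let $K \subseteq \RR^n$ be a convex body with non-empty interior and barycenter $0$. Consider the constant term $\delta_0$ on the space of Laurent
  polynomials with exponents in the interior of $K$. Then
  \begin{equation*}
    \brr(\delta_0) \geq \frac{n!}{(n+1)^n}\vol(K)\text{.}
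  \end{equation*}
\end{proposition}
\begin{proof}
  The barycenter is an interior point, so $[-1,1]^n \subseteq cK$ for some $c > 0$. Take an integer $k > c$, and let $A = kK \cap \ZZ^n$. The corresponding
  set $B$ contains $0$ and lies in the interior of $K$. So it is enough to bound the border rank of $\delta_0$ on $L_B$.

  Let $Y$ be uniformly distributed on $(k-c)K$, and let $U$ be independent of $Y$ and uniformly distributed on $[0,1)^n$. Let $Z = \lfloor Y + U\rfloor$,
  where we round each coordinate down. Then $Z \in (k-c)K + [-1,1]^n \subseteq kK$, so $Z$ takes values in $A$. The mean of $Z$ given $Y$ is $Y$, so $Z$ has
  mean $0$. Given $U$, the event $Z = m$ says that $Y$ lies in a certain unit cube. So its probability is at most $1/\vol((k-c)K)$.

  We apply Proposition \ref{proposition:balanced} to $B_0 = \{0\}$ and the distribution of $Z$. This gives
  \begin{equation}\label{equation:bergman_volume}
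    \beta_k(\delta_0) \geq (k-c)^n\vol(K)\text{.}
  \end{equation}
  By Proposition \ref{proposition:lower_bound},
  \begin{equation*}
    \brr(\delta_0) \geq \binom{n + (n+1)k}{n}^{-1}(k-c)^n\vol(K)\text{.}
  \end{equation*}
  It remains to let $k \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:monomials}]
  If $K \subseteq P$, then the interior lattice points of $K$ are interior lattice points of $P$. So (1) follows from Proposition
  \ref{proposition:volume} by restriction.

  For (2), let $P_0 = \{m \mid \langle m,u_i\rangle \geq -a_i \text{ for all } i\}$. It contains $0$ in its interior, so the function
  \begin{equation*}
    \xi \mapsto \int_{P_0}\max(1 - \langle m,\xi\rangle, 0)\, dm
  \end{equation*}
  tends to infinity with $|\xi|$. It is differentiable, with gradient $-\int_K m\, dm$, where $K = \{m \in P_0 \mid \langle m,\xi\rangle \leq 1\}$. Choose
  $\xi$ at which it attains its minimum. Then $K$ is a convex body with barycenter $0$.

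  The polytope \eqref{equation:polytope} for $ja$ contains $jK$, which gives the lower bound. Its interior lattice points are the lattice points of
  $jP_0$. Those with $\langle m,\xi\rangle \leq 0$ lie in $jK$. So the upper bound follows from Proposition \ref{proposition:lattices}.
\end{proof}

\section{Examples}\label{section:examples}

The bound of Theorem \ref{theorem:monomials} is exact whenever a certain simplex fits into $P$. We first state this in general, and then look at
particular varieties.

\begin{proposition}\label{proposition:exact}
  Suppose $u_1,\dots,u_n$ are linearly independent. For $i \leq n$, define $m_i \in \RR^n$ by $\langle m_i,u_i\rangle = a_i + 1$ and $\langle
  m_i,u_j\rangle = 0$ for the other $j \leq n$. Suppose that all $m_i$ are integral, and that $P$ contains the simplex
  \begin{equation*}
    K = \{t_1m_1 + \dots + t_nm_n \mid t_i \geq -1,\ t_1 + \dots + t_n \leq 1\}\text{.}
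  \end{equation*}
  Then
  \begin{equation*}
    \brr(y^a) = \frac{(a_1 + 1)\cdots(a_n + 1)}{|\det(u_1,\dots,u_n)|}\text{.}
  \end{equation*}
  If $K = P$, then this is also the rank $\rr(y^a)$.
\end{proposition}
\begin{proof}
  The right-hand side is the index of the lattice $\Lambda$ generated by the $m_i$. The simplex $K$ has barycenter $0$ and volume $[\ZZ^n :
  \Lambda](n+1)^n/n!$. So Theorem \ref{theorem:monomials} gives the lower bound.

  A point $\sum t_im_i \in \Lambda$ in the interior of $P$ has all $t_i \geq 0$. So the upper bound follows from Proposition \ref{proposition:lattices},
  with $\xi$ such that $\langle m_i,\xi\rangle = 1$ for all $i$. If $K = P$, then $0$ is the only such point. In this case the average over
  $\operatorname{Hom}(\ZZ^n/\Lambda,\CC^*)$ is equal to $\delta_0$, and no limit is needed.
\end{proof}

In the tables below we compare the border rank with the best catalecticant bound. For $y^a$ the latter is the largest number of monomials of one degree
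which divide $x^a$.

\subsection{Weighted projective spaces}

Let $X = \PP(w_0,\dots,w_n)$, where $w_0 = 1$ and $\gcd(w_1,\dots,w_n) = 1$. The ray generators are $u_i = e_i$ for $i \geq 1$, and $u_0 = -\sum_{i \geq
1}w_ie_i$. Let $F = y_0^{a_0}\cdots y_n^{a_n}$ have very ample degree, and put $c_i = w_i(a_i + 1)$. Checking the vertices of $K$, we see that Proposition
\ref{proposition:exact} applies if
\begin{equation*}
  \max(c_1,\dots,c_n) \leq \frac{c_0 + \dots + c_n}{n+1}\text{.}
\end{equation*}
In this case $\brr(F) = (a_1 + 1)\cdots(a_n + 1)$. For instance:
\begin{center}
  \begin{tabular}{|c|c|c|c|}
    \hline
    $X$ & $F$ & catalecticant bound & $\brr(F)$ \\
    \hline
    $\PP(1,1,4)$ & $y_0^9y_1^7y_2$ & $14$ & $16$ \\
    $\PP^6$ & $y_0y_1\cdots y_6$ & $35$ & $64$ \\
    \hline
  \end{tabular}
\end{center}

On $\PP^n$ this value is the upper bound of \cite[Theorem 11.2]{landsberg_teitler}, in agreement with the conjecture stated in \cite{oeding}. Our
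condition says that the second largest exponent is at most the average exponent. In \cite[Theorem 8.21]{mandziuk_ventura} the same value is obtained
under a different condition, namely $a_0 \geq a_1 + \dots + a_n - 2$ with $a_0$ the largest exponent.

\begin{remark}\label{remark:sharpness}
  For $F = (y_0\cdots y_n)^j$ on $\PP^n$ we have $K = P$ and $\brr(F) = (j+1)^n$. So the constant in Theorem \ref{theorem:monomials} cannot be improved.
  By \eqref{equation:bergman_volume}, for this $F$ the lower bound of Theorem \ref{theorem:duality} tends to $\brr(F)$ as $k \to \infty$.

  Now let $F$ be a general form of degree $d$ on $\PP^n$. Counting dimensions, we get $\brr(F) \geq \binom{n+d}{n}/(n+1)$. On the other hand, for fixed $k$
  and $d \to \infty$,
  \begin{equation*}
    k^{-n}\beta_k(F) \leq k^{-n}\#A = (1 + o(1))\binom{n+d}{n}\text{.}
  \end{equation*}
  So for general forms the upper bound of Theorem \ref{theorem:duality}(2) is asymptotically sharp up to the factor $n+1$. In particular, the
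  exponential gap between the two bounds cannot be avoided with this invariant.
\end{remark}

\subsection{Fake weighted projective plane}

Let $X$ be the surface with ray generators $u_0 = (-1,-1)$, $u_1 = (2,-1)$, $u_2 = (-1,2)$, and let $F = (y_0y_1y_2)^{3j-1}$ for $j \geq 1$. Here $m_1 =
(2j,j)$, $m_2 = (j,2j)$, and $K = P$. By Proposition \ref{proposition:exact},
\begin{equation*}
  \rr(F) = \brr(F) = 3j^2\text{.}
\end{equation*}
The case $j = 1$ is the last example of \cite[Section 7]{galazka}, where the catalecticant bound is enough. For $j = 2$ it is no longer enough:
\begin{center}
  \begin{tabular}{|c|c|c|c|}
    \hline
    $F$ & catalecticant bound & $\brr(F)$ & $\rr(F)$ \\
    \hline
    $y_0^5y_1^5y_2^5$ & $9$ & $12$ & $12$ \\
    \hline
  \end{tabular}
\end{center}

\subsection{Hirzebruch surface $\mathbb{F}_1$}

Here we use a body which is not a simplex. Take the ray generators $(1,0)$, $(-1,-1)$, $(0,1)$, $(0,-1)$, and let $F$ be the product of the four
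variables. Then
\begin{equation*}
  P = \{(s,t) \in \RR^2 \mid s \geq -2,\ s + t \leq 2,\ -2 \leq t \leq 2\}\text{.}
\end{equation*}
The barycenter of this trapezoid lies below the origin. The part $K$ given by $t \geq 2 - 2\sqrt{3}$ has barycenter $0$ and area $6 + 4\sqrt{3}$. Theorem
\ref{theorem:monomials} gives
\begin{equation*}
  \brr(F) \geq \tfrac{2}{9}(6 + 4\sqrt{3}) > 2.87\text{.}
\end{equation*}
This agrees with the value $\brr(F) = 3$ found in \cite[Section 7]{galazka}.

\begin{thebibliography}{99}

\bibitem{berman_berndtsson}
R.~J. Berman and B.~Berndtsson.
The volume of K\"ahler-Einstein Fano varieties and convex bodies.
\emph{J. Reine Angew. Math.}, 723:127--152, 2017.

\bibitem{berndtsson}
B.~Berndtsson.
Curvature of vector bundles associated to holomorphic fibrations.
\emph{Ann. of Math. (2)}, 169:531--560, 2009.

\bibitem{berndtsson_lempert}
B.~Berndtsson and L.~Lempert.
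A proof of the Ohsawa-Takegoshi theorem with sharp estimates.
\emph{J. Math. Soc. Japan}, 68:1461--1472, 2016.

\bibitem{buczynska_buczynski}
W.~Buczy\'nska and J.~Buczy\'nski.
Apolarity, border rank, and multigraded Hilbert scheme.
\emph{Duke Math. J.}, 170:3659--3702, 2021.

\bibitem{buczynski}
J.~Buczy\'nski.
Cactus barriers.
arXiv:2602.11309, 2026.

\bibitem{christandl_gesmundo_jensen}
M.~Christandl, F.~Gesmundo, and A.~K. Jensen.
Border rank is not multiplicative under the tensor product.
\emph{SIAM J. Appl. Algebra Geom.}, 3:231--255, 2019.

\bibitem{cox_little_schenck}
D.~A. Cox, J.~B. Little, and H.~K. Schenck.
\emph{Toric varieties}.
American Mathematical Society, 2011.

\bibitem{volume_sampling}
A.~Deshpande, L.~Rademacher, S.~Vempala, and G.~Wang.
Matrix approximation and projective clustering via volume sampling.
\emph{Theory Comput.}, 2:225--247, 2006.

\bibitem{dolezalek_michalek}
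M.~Dole\v{z}\'alek and M.~Micha\l{}ek.
Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus.
arXiv:2602.12762, 2026.

\bibitem{ehrhart}
E.~Ehrhart.
Une g\'en\'eralisation probable du th\'eor\`eme fondamental de Minkowski.
\emph{C. R. Acad. Sci. Paris}, 258:4885--4887, 1964.

\bibitem{fujita}
K.~Fujita.
Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds.
\emph{Amer. J. Math.}, 140:391--414, 2018.

\bibitem{galazka}
M.~Ga\l{}\k{a}zka.
Multigraded apolarity.
arXiv:1601.06211.

\bibitem{landsberg}
J.~M. Landsberg.
\emph{Tensors: geometry and applications}.
American Mathematical Society, 2012.

\bibitem{landsberg_ottaviani}
J.~M. Landsberg and G.~Ottaviani.
Equations for secant varieties of Veronese and other varieties.
\emph{Ann. Mat. Pura Appl. (4)}, 192:569--606, 2013.

\bibitem{landsberg_teitler}
J.~M. Landsberg and Z.~Teitler.
On the ranks and border ranks of symmetric tensors.
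\emph{Found. Comput. Math.}, 10:339--366, 2010.

\bibitem{liu}
J.~Liu.
The equality case of Ehrhart's volume conjecture.
arXiv:2608.01040, 2026.

\bibitem{mandziuk_ventura}
T.~Ma\'ndziuk and E.~Ventura.
Border apolarity and varieties of sums of powers.
arXiv:2310.19625, 2023.

\bibitem{milman_pajor}
V.~D. Milman and A.~Pajor.
Entropy and asymptotic geometry of non-symmetric convex bodies.
\emph{Adv. Math.}, 152:314--335, 2000.

\bibitem{oeding}
L.~Oeding.
Border ranks of monomials.
arXiv:1608.02530, 2016.

\bibitem{openai}
OpenAI.
\emph{Ten advances in mathematics and theoretical computer science}.
Chapter 8: The sharp inequality in Ehrhart's volume conjecture. 2026.

\bibitem{rubinstein_tian_zhang}
Y.~A. Rubinstein, G.~Tian, and K.~Zhang.
Basis divisors and balanced metrics.
\emph{J. Reine Angew. Math.}, 778:171--218, 2021.

\end{thebibliography}

\end{document}
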